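# Lamplighters in finite volume and the boundedness of diffeomorphism groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every conjugation-invariant norm is bounded on the identity component of the group of compactly supported volume-preserving diffeomorphisms of a finite-volume ball, or of a closed simply connected manifold, of dimension at least three. These groups are also uniformly perfect. This solves a problem of Burago, Ivanov and Polterovich. One step of the proof also shows that $\mathrm{Diff}_0(M)$ is bounded and uniformly perfect for every closed 4-manifold $M$.

## 1. Introduction

All manifolds and maps are $C^\infty$. For a manifold $W$, let $\mathrm{Diff}_0(W)$ be the group of time-one maps of compactly supported isotopies. If $W$ carries a volume form, let $G(W)$ be the corresponding group for volume-preserving isotopies. A group is *bounded* if every conjugation-invariant norm on it is bounded. It is *uniformly perfect* if its commutator length, written $\mathrm{cl}$, is finite and bounded.

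Burago, Ivanov and Polterovich [BIP, §1.3.2] posed the following problem.

> Let $n\ge3$. Does $G(S^n)$ admit an unbounded conjugation-invariant norm? Does $G(B)$, for an open $n$-ball $B$ of finite volume?

The answer to both questions is no.

**Theorem A.** *Let $n\ge 3$.*

1. *If $B$ is an open $n$-ball of finite volume, then $G(B)$ is bounded and each of its elements is a product of $7$ commutators.*
2. *If $M$ is a closed simply connected $n$-manifold with a volume form, then $G(M)$ is bounded and each of its elements is a product of $7n$ commutators. For $M=S^n$, fourteen suffice.*

*In particular, these groups have no nonzero homogeneous quasimorphisms.*

**Theorem B.** *If $M$ is a closed connected manifold of dimension $n\geq3$, then $\mathrm{Diff}_0(M)$ is bounded and each of its elements is a product of $2n$ commutators.*

### Previous results

Thurston proved that the groups in Theorem A are simple [Th2, Ban]. Vanishing results were known in *infinite* volume. Kotschick [Ko] showed that $G(\mathbb R^n)$ has vanishing stable commutator length. Campagnolo, Fournier-Facio, Lodha and Moraschini [CFLM], building on Monod [Mo], showed that it is boundedly acyclic. They remark that nothing was known about the bounded cohomology in the case of a finite-volume ball with $n\ge3$.

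In finite volume the known results go the other way. Unbounded quasimorphisms exist for the disc and $S^2$ [GG], and in higher dimensions when the fundamental group is large (see [BIP, Br]). So neither the dimension hypothesis nor the hypothesis on $\pi_1$ can simply be dropped. To our knowledge every case of Theorem A is new, including the statement about quasimorphisms.

For closed $M$, boundedness and uniform perfectness of $\mathrm{Diff}_0(M)$ are due to [BIP] for spheres and 3-manifolds. Tsuboi [Ts1–3] proved them for $n\ne2,4$, and for manifolds without middle-dimensional handles. They fail for all closed surfaces other than $S^2$ (see [BHW, Bö]). Theorem B is new for $n=4$, the remaining dimension. In even dimensions $n\ge6$ it gives a bound independent of $M$, whereas the general bounds of [Ts3, FRY] depend on a triangulation.

### Method

Monod [Mo] proves vanishing theorems by finding a lamplighter group $H\wr\mathbb Z$ inside a transformation group. He stresses that only finitely many commuting copies of $H$ are used at any one time, so the method applies where infinite pasting is impossible.

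In finite volume no open set has infinitely many disjoint copies. But a sequence of sets whose volumes tend to zero eventually has room for any prescribed number of copies. We therefore apply the lamplighter idea to *asymptotically negligible* diffeomorphisms, in the commutator-length form found in [BIP]. The result is that, up to five commutators, a product of commutators is insensitive to changes of its entries on sets of small volume (§4). This lets us replace diffeomorphisms by discontinuous piecewise affine maps, for which the problem becomes algebraic (§§5–6).

A set of small volume may enclose a large region, and then it cannot be displaced. The fragmentation lemma of §3 removes this difficulty and also proves Theorem B.

## 2. Standard facts

Throughout, $n\ge3$ and $[a,b]=aba^{-1}b^{-1}$. For a tuple $a=(a_1,\dots,a_{2m})$ we write
$$w(a)=[a_1,a_2]\cdots[a_{2m-1},a_{2m}].$$
A *ball*, unless called open, is a smoothly embedded closed $n$-disc $B$, and $G(B)$ means $G(\operatorname{int}B)$. "Volume-preserving" means preserving the volume form. Put
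$$X=(0,1)^n,\qquad G=G(X).$$
Up to scale, every open ball of finite volume is volume-preservingly diffeomorphic to $X$ [GS].

**Thurston's theorems** ([Th1], [Th2], [Ban, Chs. 2 and 5]). For connected $W$, the group $\mathrm{Diff}_0(W)$ and the kernel of the flux homomorphism on $G(W)$ are simple. The flux takes values in a quotient of $H_c^{n-1}(W;\mathbb R)\cong H_1(W;\mathbb R)$. Hence $G(W)$ is simple, and so perfect, when $W$ is simply connected.

We use Moser's theorem [Mos] in three standard forms. Let $W$ be connected.

**(M1)** Two volume forms on $W$ whose difference has compact support and integral zero are related by an element of $\mathrm{Diff}_0(W)$. By the parametric version, every volume-preserving element of $\mathrm{Diff}_0(W)$ lies in $G(W)$.

**(M2)** Let $K\subset W$ be a finite disjoint union of balls. Every volume-preserving embedding of a neighbourhood of $K$ into $W$ agrees near $K$ with an element of $G(W)$. Indeed, extend it by the disc theorem and correct the volume form on the connected manifold $W\setminus K$.

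**(M3)** Let $D$ be an open cube, and let $C$ be a ball or a compact subset of $\mathbb R^n$, with $\operatorname{vol}C<\operatorname{vol}D$. Then a neighbourhood of $C$ embeds in $D$ preserving volume. Indeed, take any orientation-preserving embedding. Extend the transported form from a neighbourhood of the image of $C$ to a volume form on $D$ that is standard near $\partial D$ and has total volume $\operatorname{vol}D$. Then apply (M1).

## 3. Bounded fragmentation

In this section $\mathcal G$ stands for either $\mathrm{Diff}_0$ or $G$.

**Lemma 1.** *Let $W$ be an open subset of an $n$-manifold $M$, with $\mathcal G(W)$ simple. Let $\Sigma\subset M$ be a compact set that is a finite union of smooth images of manifolds of dimension at most $d$. Suppose that*
$$r(n-1-d)>n-1.$$
*Then every element of $\mathcal G(W)$ is a product $y_1\cdots y_r$ with $y_j\in\mathcal G(W\setminus\psi_j\Sigma)$, for some $\psi_j\in\mathrm{Diff}_0(M)$. The $\psi_j$ can be taken arbitrarily $C^0$-close to the identity.*

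*Proof.* Consider open sets $V\cong S^1\times U$ in $W$, where $U$ is an open $(n-1)$-ball. In the volume-preserving case, require the volume form on $V$ to be invariant under rotation of $S^1$. A *twist* is a map
$$(\theta,u)\mapsto(\theta+h(u),u),\qquad h\in C_c^\infty(U,\mathbb R),$$
extended by the identity. Twists lie in $\mathcal G(W)$, and nontrivial ones exist: use cylindrical coordinates in a chart. The set of twists is closed under inversion and conjugation, so by simplicity it generates $\mathcal G(W)$.

Fix a metric on $M$ and $\rho>0$, and allow only $\psi_j$ at uniform distance less than $\rho$ from the identity. It suffices to show that the set of products $y_1\cdots y_r$ of the required form is stable under left multiplication by a twist $s$. Let $s$ be given by $V$ and $h$, and let $\pi:V\to U$ be the projection. Put
$$P_0=1,\qquad P_j=y_1\cdots y_j,\qquad \Sigma_j=P_{j-1}\psi_j\Sigma .$$

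We first perturb the $\psi_j$, keeping the $y_j$ fixed, so that
$$\pi(\Sigma_1\cap V)\cap\dots\cap\pi(\Sigma_r\cap V)=\varnothing. \tag{1}$$
Compose the flows of finitely many compactly supported vector fields that span $TM$ along $\bigcup_j\psi_j\Sigma$. This gives a family $\varphi_v$, with $\varphi_0=1$, such that $v\mapsto\varphi_v(x)$ is a submersion for small $v$ and all $x$ in that compact set. The submanifold
$$\Delta=\{(x_1,\dots,x_r)\in V^r:\pi(x_1)=\dots=\pi(x_r)\}$$
has codimension $(r-1)(n-1)>rd$. By parametric transversality, $\prod_jP_{j-1}\varphi_{v_j}\psi_j\Sigma$ misses $\Delta$ for almost all small $(v_1,\dots,v_r)$. Replacing $\psi_j$ by $\varphi_{v_j}\psi_j$ gives (1). The condition $y_j\in\mathcal G(W\setminus\psi_j\Sigma)$ survives a small perturbation, since the isotopy defining $y_j$ has compact support.

By (1), the compact sets $L_j=\pi(\Sigma_j\cap\pi^{-1}(\operatorname{supp}h))$ have empty intersection. Choose a partition of unity $(\chi_j)$ subordinate to the cover $(U\setminus L_j)$ of $U$, and let $s_j$ be the twist with function $\chi_jh$. Then $s=s_1\cdots s_r$ and $s_j\in\mathcal G(W\setminus\Sigma_j)$. Hence
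$$y_j'=P_{j-1}^{-1}s_jP_j=(P_{j-1}^{-1}s_jP_{j-1})\,y_j$$
lies in $\mathcal G(W\setminus\psi_j\Sigma)$. The product telescopes to $y_1'\cdots y_r'=s\,y_1\cdots y_r$. ∎

**Corollary 2.** *Let $K\subset X$ be a finite disjoint union of balls. Every element of $G(X\setminus K)$ is a product $y_1y_2y_3$, where $y_j\in G(B_j)$ for a ball $B_j\subset X\setminus K$.*

*Proof.* The manifold $W=X\setminus K$ is simply connected. Let $\Sigma\subset\mathbb R^n$ be a polygonal path meeting both $\mathbb R^n\setminus\overline X$ and the interior of every component of $K$. Small perturbations of $\Sigma$ still meet these sets. Apply Lemma 1 with $M=\mathbb R^n$, $d=1$ and $r=3$. Each factor comes from an isotopy supported in a compact set $C\subset W$ such that $K$ lies in the unbounded component $\Omega$ of $\mathbb R^n\setminus C$.

Choose a convex ball $B_0\subset X$ with $C\cup K$ in its interior. The set $\Omega\cap X$ is connected and contains $X\setminus B_0$. By the disc theorem, some $\psi\in\mathrm{Diff}_0(\Omega\cap X)$ moves $K$ off $B_0$. The ball $\psi^{-1}(B_0)$ misses $K$ and contains $C$ in its interior. ∎

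**Proof of Theorem B.** Choose a self-indexing Morse function $\mu$ on $M$ and put $H=\{\mu<3/2\}$. This open manifold has an exhausting Morse function with finitely many critical points, all of index at most $1<n/2$. Such a manifold is *portable*, so $\mathrm{Diff}_0(H)$ is bounded and has commutator length at most $2$ [BIP, §1.3.1].

Let $\Sigma$ be the set of points whose downward gradient trajectory never enters $H$. It is compact. It is also the union of the ascending manifolds of the critical points of index at least $2$, and these have dimension at most $n-2$. The downward flow carries every compact subset of $M\setminus\Sigma$ into $H$.

By Lemma 1 with $d=n-2$ and $r=n$, every element of $\mathrm{Diff}_0(M)$ is therefore a product of $n$ conjugates of elements of $\mathrm{Diff}_0(H)$. Both assertions follow. ∎

**Corollary 3.** *If $M$ is closed and simply connected, every element of $G(M)$ is a product of $n$ elements, each lying in $G(B)$ for some open ball $B\subset M$. For $M=S^n$, two suffice.*

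*Proof.* For $S^n$, apply Lemma 1 with $\Sigma$ a point and $r=2$. By Perelman's theorem this covers $n=3$.

For $n\ge4$, use $\Sigma$ and $H$ from the preceding proof. The closure of $H$ is a regular neighbourhood of a finite graph. In a simply connected manifold of dimension at least $4$, such a graph lies in the interior of a ball, because homotopic systems of embedded arcs are isotopic by general position. Hence every compact subset of $M\setminus\psi_j\Sigma$ lies in an open ball. Apply Lemma 1 with $r=n$. ∎

## 4. Lamplighters absorb errors of small volume

### A group of measurable maps

Let $\widetilde{SL}_n(\mathbb R)$ be the universal cover of $SL_n(\mathbb R)$, which is a double cover. A *spin map* is a volume-preserving diffeomorphism $\varphi$ between open subsets of $\mathbb R^n$, together with a continuous lift of $D\varphi$ to $\widetilde{SL}_n(\mathbb R)$. Spin maps compose by the chain rule.

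Define a group $\mathcal P$ as follows. An element $u$ is given by a countable measurable partition $(X_j)$ of $X$ and spin maps $\varphi_j$ defined near $X_j$, such that the sets $\varphi_j(X_j)$ also partition $X$. Partitions are taken modulo null sets. The *germ* of $u$ at $x\in X_j$ is the germ of $\varphi_j$ at $x$, including the lift. Two elements are identified if their germs agree almost everywhere.

Let $\operatorname{supp}u$ be the set where the germ of $u$ differs from that of $(\mathrm{id},1)$, and put $|u|=\operatorname{vol}(\operatorname{supp}u)$. This is a conjugation-invariant norm. We give $\mathcal P$ the bi-invariant metric $|uv^{-1}|$.

We regard $G$ as a subgroup of $\mathcal P$ by taking the lift of $Dg$ that equals $1$ near $\partial X$. It is also the lift obtained by following any compactly supported isotopy from the identity to $g$. Thus $\operatorname{supp}g$ is compact, and $|g|\le\operatorname{vol}W$ when $g\in G(W)$ for an open set $W\subset X$.

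**Lemma 4.** *$G$ is dense in $\mathcal P$.*

*Proof.* Let $u$ be given by $(X_j,\varphi_j)$. Choose finitely many disjoint compact sets $C_j\subset X_j$ with disjoint images and total volume close to $1$. They have disjoint open neighbourhoods in $X$ whose images under the $\varphi_j$ are disjoint and lie in $X$. By Vitali's theorem, finitely many disjoint round balls in these neighbourhoods cover nearly all of $\bigcup C_j$. By (M2), some $g\in G$ agrees near each ball with the relevant $\varphi_j$.

If the lifts disagree on one of the balls, precompose $g$ with a map that rotates the concentric spheres about a fixed codimension-two axis. Take the angle to be $2\pi$ near that ball and $0$ outside a slightly larger one. This changes the lift on the ball without changing the map there. After these corrections, $g$ and $u$ have the same germs outside a set of arbitrarily small volume. ∎

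**Lemma 5.** *If $g\in G$ and $|g|<v$, then $g=y_1y_2y_3$, where $y_j\in G(B_j)$ for a ball $B_j\subset X$ of volume less than $v$.*

*Proof.* Choose a disjoint union $K$ of $k$ round balls in $X\setminus\operatorname{supp}g$ with $\operatorname{vol}(X\setminus K)<v$. An isotopy from $1$ to $g$ restricts to a loop in the space of orientation-preserving embeddings $K\to X$. Taking centres and derivatives at centres identifies this space, up to weak homotopy equivalence, with
$$\mathrm{Conf}_k(X)\times GL_n^+(\mathbb R)^k .$$
The ordered configuration space $\mathrm{Conf}_k(X)$ is simply connected because $n\ge3$. The loops in $GL_n^+(\mathbb R)$ are null-homotopic because the lift of $Dg$ equals $1$ on $K$. So the loop of embeddings is null-homotopic.

By the Palais–Cerf fibration theorem (isotopy extension with parameters), there is a compactly supported isotopy from $1$ to $g$ that fixes $K$ pointwise. After shrinking $K$ slightly, (M1) gives $g\in G(X\setminus K)$. Apply Corollary 2. ∎

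### The absorption principle

The next computation is the one in [BIP, §2]. It is the commutator-length counterpart of Monod's vanishing theorem for lamplighters.

**Lemma 6.** *Fix $m$, and let $D$ be a sufficiently small open cube centred in $X$. Every product of $m$ commutators in $G(D)$ is a product of two commutators $[\nu,g]$ in $G$ with $|\nu|\le m\operatorname{vol}D$.*

*Proof.* By (M2) there is $t\in G$ such that $D,tD,\dots,t^mD$ are disjoint. For $h\in G(D)$ write $h^{(i)}=t^iht^{-i}$. Copies with different indices $0\le i\le m$ commute.

Let $z=c_1\cdots c_m$ with $c_i=[a_i,b_i]$, and put $p=\prod_{i=0}^{m-1}(c_{i+1}\cdots c_m)^{(i)}$. Then $[p,t]=z\prod_{i=1}^m(c_i^{-1})^{(i)}$, so
$$z=[p,t]\cdot\Big[\prod_{i=1}^ma_i^{(i)},\ \prod_{i=1}^mb_i^{(i)}\Big].\qquad∎$$

In any group with a homomorphism to $\mathcal P$, we pull back $|\cdot|$ and call $[\nu,g]$ an *$\varepsilon$-commutator* if $|\nu|<\varepsilon$. The set of $\varepsilon$-commutators is closed under conjugation. It is closed under inversion since $[\nu,g]^{-1}=[g\nu g^{-1},g^{-1}]$. The identity $[\nu a,b][a,b]^{-1}=[\nu,aba^{-1}]$ then gives:

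**(2)** If $|a_ib_i^{-1}|<\varepsilon$ for $1\le i\le 2m$, then $w(a)w(b)^{-1}$ is a product of $2m$ $\varepsilon$-commutators.

**Proposition 7.** *For all $m$ and $\eta>0$ there is $\varepsilon>0$ such that every product of $m$ $\varepsilon$-commutators in $G$ is a product of five $\eta$-commutators in $G$.*

*Proof.* Let $z=\prod_{i=1}^m[\nu_i,g_i]$ with $|\nu_i|<\varepsilon$. We shall use twice that $(y_1y_2y_3)(y_1'y_2'y_3')^{-1}$ is a product of conjugates of the three elements $y_jy_j'^{-1}$.

By Lemma 5, write $\nu_i=y_{i1}y_{i2}y_{i3}$ with $y_{ij}\in G(B_{ij})$ and $\operatorname{vol}B_{ij}<\varepsilon$. Choose a finite disjoint union of balls $K$, missing all $B_{ij}$ and all $g_iB_{ij}$, such that $W=X\setminus K$ has volume less than $6m\varepsilon$. By (M2) in $W$, the elements $y_{ij}$ and $g_iy_{ij}g_i^{-1}$ are conjugate in $G(W)$. Hence $z$ is a product of $3m$ commutators in $G(W)$.

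By Corollary 2 we can also write $z=y_1y_2y_3$, with $y_j\in G(B_j)$ for balls $B_j\subset W$. Choose a relatively compact open set $W_0\subset W$ containing the $B_j$, large enough that the entries of the $3m$ commutators lie in $G(W_0)$.

Let $D$ be the central cube of volume $6m\varepsilon$. By (M3) there is a volume-preserving embedding $e:W_0\to D$. It induces a homomorphism $e_*:G(W_0)\to G(D)$. For small $\varepsilon$, Lemma 6 shows that $e_*z$ is a product of two $\eta$-commutators.

The embedding $e$ need not extend to an element of $G$. But by (M2) it agrees on each $B_j$ with some $h_j\in G$, so $e_*y_j=h_jy_jh_j^{-1}$. Thus $z(e_*z)^{-1}$ is a product of conjugates of the three commutators $[y_j,h_j]$. Since $|y_j|<6m\varepsilon$, these are $\eta$-commutators for small $\varepsilon$. ∎

### A central extension

Let $\widehat G$ be the group of sequences in $G$ that converge in $\mathcal P$. By Lemma 4, the limit map $\widehat G\to\mathcal P$ is onto. Let $Z$ be the set of sequences $(z_k)$ such that, for every $\eta>0$, the element $z_k$ is a product of five $\eta$-commutators for all large $k$. Such sequences tend to $1$. By Proposition 7, $Z$ is a subgroup of $\widehat G$, and it is clearly normal.

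If $\nu_k\to1$, then $([\nu_k,g_k])\in Z$ for every $(g_k)$. So $E=\widehat G/Z$ is a central extension
$$1\to A\to E\to\mathcal P\to1 .$$
It has the following property.

**(3)** Suppose $\alpha\in E$ and there is a fixed $m$ such that, for every $\varepsilon>0$, $\alpha$ is a product of $m$ $\varepsilon$-commutators in $E$. Then $\alpha=1$.

Indeed, for each $\varepsilon$, the terms of a sequence representing $\alpha$ are eventually products of $m+5$ $\varepsilon$-commutators. By Proposition 7 that sequence lies in $Z$.

## 5. Piecewise affine maps

Let $\Lambda$ be the preimage of $SL_n(\mathbb Q)$ in $\widetilde{SL}_n(\mathbb R)$. A *rational affine* spin map has the form $x\mapsto\lambda x+v$, with *linear part* $\lambda\in\Lambda$ and $v\in\mathbb Q^n$. Let $F\le\mathcal P$ consist of the elements whose germs are rational affine almost everywhere, with only finitely many linear parts.

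For $Y\subset X$ of positive measure, let $H(Y)\le F$ consist of the elements supported in $Y$ whose linear part is constant on $Y$. Let $T(Y)\le H(Y)$ be the subgroup with linear part $1$, and put $T=T(X)$. We use four facts.

**(F1)** Measurable subsets of $\mathbb R^n$ of equal finite volume are equidecomposable, modulo null sets, by countably many rational translations. This follows by exhaustion from the ergodicity of $\mathbb Q^n$. Applying it to $\lambda Y$ and $Y$ gives an exact sequence
$$1\to T(Y)\to H(Y)\to\Lambda\to1.$$

**(F2)** $T(Y)$ is the full group of an ergodic equivalence relation preserving a finite nonatomic measure. It is therefore uniformly perfect (Fathi [Fa], Eigen [Ei]; see [Ke, §4]).

**(F3)** $\Lambda$ is uniformly perfect, and $H_2(\Lambda;\mathbb Z)$ is torsion.

For the first claim, Gaussian elimination writes each element of $SL_n(\mathbb Q)$ as a bounded product of elementary matrices, and these are commutators. The nontrivial element of $\ker(\Lambda\to SL_n(\mathbb Q))$ is the commutator of lifts of $\operatorname{diag}(-1,-1,1,1,\dots)$ and $\operatorname{diag}(1,-1,-1,1,\dots)$. For the second claim, $\Lambda$ is a perfect central extension of $SL_n(\mathbb Q)$, so $H_2(\Lambda)$ embeds in $H_2(SL_n(\mathbb Q))=K_2(\mathbb Q)$ (Steinberg, Matsumoto). This group is torsion by Tate's computation. See [St] and [Mi, §11].

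In particular, every $H(Y)$ is perfect.

**(F4)** In a central extension, $w(\tilde x)$ does not depend on the choice of lifts $\tilde x_i$ of the $x_i$. Evaluating it on relations $w(x)=1$ in a subgroup of the base defines a homomorphism from $H_2$ of that subgroup to the kernel. The extension splits over a perfect subgroup exactly when this homomorphism is trivial, and the splitting is then unique. If two subgroups commute and one is perfect, their lifts commute, since the commutator pairing is bimultiplicative.

**Proposition 8.** *The group $F$ is uniformly perfect, and $E\to\mathcal P$ splits over $F$.*

*Proof.* Let $x\in F$, and choose a finite partition $(Y_j)$ of $X$ on whose pieces the linear part of $x$ is constant. By (F1),
$$x=u\prod_jh_j,\qquad u\in T,\quad h_j\in H(Y_j). \tag{4}$$
By (F3), each $h_j$ is an element of $T(Y_j)$ times a bounded number of commutators in $H(Y_j)$. The groups $H(Y_j)$ commute, so $x$ is an element of $T$ times a bounded number of commutators. By (F2), $F$ is uniformly perfect.

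*Step 1: splitting over $T$.* Let $S_q\le T$ be the symmetric group permuting the $q^n$ grid cubes of side $1/q$ by translations. We have $S_q\le S_{q'}$ when $q$ divides $q'$. The union of the $S_q$ is dense in $T$: approximate finitely many pieces of a given element by unions of grid cubes.

First suppose $w(x)=1$ with all $x_i\in S_q$. Replacing $q$ by $2q$, we may assume that the $x_i$ are even and $q^n\ge8$. The alternating group in question is then perfect, with $H_2=\mathbb Z/2$. Bisect all cubes once more in every direction. This embeds the alternating group diagonally in a product of $2^n$ commuting copies of itself, which are conjugate in $T$. By (F4), the relation evaluates in each copy to the same $\alpha\in A$, and $\alpha^2=1$. Hence $w(\tilde x)=\alpha^{2^n}=1$.

Now suppose $w(x)=1$ with $x\in T^{2m}$. Given $\varepsilon$, choose $q$ and $x_i'\in S_q$ within $\varepsilon$ of $x_i$. Then $w(x')$ is an even permutation with $|w(x')|<4m\varepsilon$. Every even permutation is a commutator in the symmetric group of its support, so $w(x')=[u,u']$ with $u,u'\in S_q$ and $|u|<4m\varepsilon$. The preceding paragraph gives $w(\tilde x')=[\tilde u,\tilde u']$. By (2), $w(\tilde x)$ is a product of $2m+1$ commutators, each a $4m\varepsilon$-commutator. By (3), $w(\tilde x)=1$. So there is a splitting $s:T\to E$.

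*Step 2: splitting over $H(Y)$.* By uniqueness of splittings, $s(T(Y))$ is normal in the preimage of $H(Y)$ in $E$. The quotient is a central extension of $\Lambda$ by $A$, and it defines a homomorphism $\kappa_Y:H_2(\Lambda)\to A$. Explicitly, let $\xi$ be represented by a relation $w(\lambda)=1$, and choose any $x_i\in H(Y)$ with linear parts $\lambda_i$. Then
$$\kappa_Y(\xi)=w(\tilde x)\,s(w(x))^{-1}.$$

By (F3), $\xi$ has finite order $d$. Partition $Y$ into sets $Y_1,\dots,Y_d$ of equal volume. Choosing the $x_i$ to preserve every $Y_j$ gives $\kappa_Y(\xi)=\prod_j\kappa_{Y_j}(\xi)$. Conjugation by elements of $T$ shows that the factors are equal. Thus
$$\kappa_Y(\xi)=\kappa_{Y_1}(\xi)^d=1.$$
In particular, $w(x)=1$ in $H(Y)$ implies $w(\tilde x)=1$. So there is a unique splitting $s_Y:H(Y)\to E$.

Uniqueness gives three compatibilities.

- (a) $s_Y=s$ on $T(Y)$.
- (b) $s(u)s_Y(h)s(u)^{-1}=s_{uY}(uhu^{-1})$ for $u\in T$ and $h\in H(Y)$.
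- (c) If $(Y_j)$ is a finite partition of $Y$ and the $h_j\in H(Y_j)$ all have the same linear part, then $s_Y(\prod h_j)=\prod s_{Y_j}(h_j)$.

For (c), note that these products form an extension of $\Lambda$ by $\prod T(Y_j)$, which is a perfect group. Both sides are splittings over it.

*Step 3: splitting over $F$.* For $x$ as in (4), put
$$\sigma(x)=s(u)\prod_j s_{Y_j}(h_j).$$
For a fixed partition, the $h_j$ are determined up to $T(Y_j)$, so (a) shows that $\sigma(x)$ does not depend on their choice. By (c) it is unchanged when the partition is refined. Hence $\sigma$ is well defined.

Given $x,x'\in F$, choose $(Y_j)$ so that $x'$ has constant linear part on each $Y_j$ and $x$ has constant linear part on each $x'Y_j$. Write $x'=u'h'$ and $x=uh$, with $u,u'\in T$, $h'\in\prod H(Y_j)$ and $h\in\prod H(u'Y_j)$. Then
$$xx'=uu'\cdot(u'^{-1}hu')h'$$
has the form (4), and (b) gives $\sigma(xx')=\sigma(x)\sigma(x')$. ∎

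**Corollary 9.** *There is $c_1=c_1(n)$ with the following property. For each $m$ there is $\varepsilon>0$ such that $\mathrm{cl}_G(w(a))\le c_1$ whenever $a_1,\dots,a_{2m}\in G$ are all at distance less than $\varepsilon$ from $F$.*

*Proof.* Let $c_0$ bound the commutator length of $F$. Choose $x_i\in F$ with $|a_ix_i^{-1}|<\varepsilon$, and sequences $g_{i,k}\to x_i$ with $g_{i,k}\in G$. Write $g_k=(g_{1,k},\dots,g_{2m,k})$.

The class of the sequence $(w(g_k))$ in $E$ is $w(\tilde x)=\sigma(w(x))$, which is a product of $c_0$ commutators. By the definition of $Z$, we have $\mathrm{cl}_G(w(g_k))\le c_0+5$ for large $k$. If $\varepsilon$ is small in terms of $m$, then (2) and Proposition 7 show that $w(a)w(g_k)^{-1}$ is a product of five commutators for large $k$. Take $c_1=c_0+10$. ∎

## 6. From piecewise affine maps to diffeomorphisms

For a compact cube $Q\subset X$, let $\mathcal V(Q)$ be the group of volume-preserving diffeomorphisms equal to the identity outside $Q$. It is a Polish group in the $C^\infty$ topology. Put $Q_0=[\frac18,\frac78]^n$.

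**Lemma 10.** *There are $c_2$ and an identity neighbourhood $\mathcal U\subset\mathcal V(Q_0)$ such that $\mathcal U\subset G$ and $\mathrm{cl}_G\le c_2$ on $\mathcal U$.*

*Proof.* An element of $\mathcal V(Q)$ that is $C^1$-close to the identity is linearly isotopic to it. By (M1), $\mathcal V(Q)\cap G$ is therefore an open subgroup of $\mathcal V(Q)$, and so is Polish.

Let compact cubes $Q_j$ increase to $X$. Let $A_j$ be the set of elements of $\mathcal V(Q_0)$ that are products of $j$ commutators in $\mathcal V(Q_j)\cap G$. These sets are analytic, so they have the Baire property. They cover $\mathcal V(Q_0)\cap G$ because $G$ is perfect. Hence some $A_j$ is nonmeagre, and by Pettis's theorem $A_jA_j^{-1}$ is an identity neighbourhood. ∎

Consider families $g_\delta\in G$ defined for small $\delta>0$, extended by the identity to $\mathbb R^n$. Call such a family *flat* if the maps $x\mapsto\delta^{-1}g_\delta(\delta x)-x$ tend to $0$ as $\delta\to0$, uniformly on $\mathbb R^n$ together with each derivative. Flat families form a group. This group is preserved by conjugation by a fixed $a\in G$, because each derivative of positive order of $\delta^{-1}a^{\pm1}(\delta x)$ is uniformly bounded.

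A *layer* is a flat family in which each $g_\delta$ is a finite product of elements of $G$, called *gates*, subject to the following condition. The gates are the identity outside pairwise disjoint compact sets of diameter at most $L\delta$, all contained in a compact set $C\subset X$, where $L$ and $C$ do not depend on $\delta$. Inverting a layer, conjugating it by a fixed element of $G$, or deleting some of its gates again gives a layer.

The next proof is the familiar light-cone argument for circuits of bounded depth.

**Lemma 11.** *If $g_\delta$ is a product of finitely many layers, then $\mathrm{cl}_G(g_\delta)\le2^nc_2$ for all sufficiently small $\delta$.*

*Proof.* Suppose there are $\ell$ layers, with a common constant $L$. Put $N=2^n\ell$ and $R=4(N+1)L$. Tile $\mathbb R^n$ by grid cubes $P$ of side $R\delta$, and colour them with $2^n$ colours according to the parities of their coordinates. Assign each gate to a tile that its compact set meets. This writes $g_\delta$ as a product of $N$ monochromatic layers.

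Move the factors of the first colour to the left using $ab=(aba^{-1})a$, then those of the second colour, and so on. We obtain $g_\delta=\prod_\kappa g_{\kappa,\delta}$, where $g_{\kappa,\delta}$ is a product of layers of colour $\kappa$, each conjugated by a product of at most $N$ of the monochromatic layers. Each family $g_{\kappa,\delta}$ is flat.

Each of these layers moves points by at most $L\delta$. Since $(N+1)L\delta=R\delta/4$, the map $g_{\kappa,\delta}$ is the identity outside the concentric enlargements $\frac32P$ of the tiles of colour $\kappa$ that received a gate. The corresponding open cubes $2P$ are disjoint, and they lie in $X$ for small $\delta$.

Rescale each $2P$ onto $X$, so that $\frac32P$ becomes $Q_0$. By flatness, all the resulting pieces of $g_{\kappa,\delta}$ lie in $\mathcal U$ once $\delta$ is small. So each piece is a product of $c_2$ commutators in $G(2P)$. These groups commute with each other, which gives $\mathrm{cl}_G(g_{\kappa,\delta})\le c_2$. ∎

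**Lemma 12.** *For every $a\in G$ and $\varepsilon>0$ there is a layer $t_\delta$ such that $at_\delta$ is at distance less than $\varepsilon$ from $F$.*

*Proof.* Fix $0<\theta<1$ with $1-\theta^n<\varepsilon$. Consider the closed grid cubes $Q$ of side $\delta$ that meet $\operatorname{supp}a$, and let $x_Q$ be their centres. For small $\delta$ they lie in a fixed compact subset of $X$.

Since $SL_n(\mathbb Q)$ is dense in $SL_n(\mathbb R)$, there are rational affine maps $A_Q$ of determinant one with
$$\|A_Q(x_Q)-a(x_Q)\|\le\delta^2,\qquad\|DA_Q-Da(x_Q)\|\le\delta .$$
The volume-preserving maps
$$\varphi_Q(y)=\delta^{-1}\big(a^{-1}A_Q(x_Q+\delta y)-x_Q\big)$$
then tend to the identity in $C^\infty([-1,1]^n)$, uniformly in $Q$.

We cut them off as follows. Write $\varphi_Q(y)=b+e^J\psi(y)$, where $\psi(0)=0$, $D\psi(0)=I$, and $J$ is a small traceless matrix. The maps
$$y\mapsto\tau b+e^{\tau J}\,\psi(\tau y)/\tau,\qquad0\le\tau\le1,$$
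extend smoothly to $\tau=0$ and form a volume-preserving isotopy of embeddings from the identity to $\varphi_Q$. Its velocity fields $\xi_\tau$ are divergence-free and tend to $0$ in $C^\infty$ on $I_0=[-\frac12,\frac12]^n$.

Take the radial Poincaré primitives of the closed forms $\iota_{\xi_\tau}\mathrm{vol}$. Multiply them by a fixed function that is supported in $\operatorname{int}I_0$ and equals $1$ near $\theta I_0$. The differentials of the resulting forms define compactly supported divergence-free vector fields. Their time-one map tends to the identity in $C^\infty$, uniformly in $Q$. For small $\delta$ it equals $\varphi_Q$ on $\theta I_0$.

Rescale this map to a gate $t_Q\in G(\operatorname{int}Q)$. Then $t_\delta=\prod_Qt_Q$ is a layer. The map $at_\delta$ equals $A_Q$ on the concentric cube $\theta Q$, and it has trivial germ outside the cubes $Q$. The remaining set has volume less than $\varepsilon$. Redefining $at_\delta$ on that set by (F1) gives an element of $F$. ∎

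**Proposition 13.** *Every $f\in G$ satisfies $\mathrm{cl}_G(f)\le c_1+2^nc_2$.*

*Proof.* Since $G$ is perfect, $f=w(a)$ for some $m$ and some $a\in G^{2m}$. Take $\varepsilon$ from Corollary 9 for this $m$. Choose layers $t_{i,\delta}$ by Lemma 12, and put $a_i'=a_it_{i,\delta}$. Then $\mathrm{cl}_G(w(a'))\le c_1$.

Expanding the word shows that $w(a')w(a)^{-1}$ is a product of $4m$ conjugates of the $t_{i,\delta}^{\pm1}$ by words in the $a_j$. These words do not depend on $\delta$, so this is a product of $4m$ layers. By Lemma 11, its commutator length is at most $2^nc_2$ for small $\delta$. ∎

## 7. Proof of Theorem A

### Seven commutators

We first show that every $u\in\mathcal P$ is a limit of products of two commutators. Let $r$ be odd, and partition $X$ into sets $Y_1,\dots,Y_r$ of equal volume. By (F1), there is $\tau\in T$ such that $u\tau$ maps $Y_i$ to $Y_{i+1}$, with indices modulo $r$. Replace $u\tau$ on $Y_r$ by $(u\tau)^{-(r-1)}$. The resulting element is within $1/r$ of $u\tau$. It is an $r$-cycle in a copy of $\mathrm{Sym}(r)$ inside $\mathcal P$, and hence a commutator. Also $\tau$ is a limit of even grid permutations, which are commutators. This proves the claim.

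By Lemma 4, any $f\in G$ can thus be written as $f=[a,b][c,d]\,\nu$ in $G$, with $|\nu|$ as small as we like. Choose a cube $D$ for which Lemma 6 applies with $m=c_1+2^nc_2$, and arrange that $|\nu|<\operatorname{vol}D$.

By Lemma 5, (M3) and (M2), we have $\nu=y_1y_2y_3$ with each $y_j$ conjugate in $G$ to some $y_j'\in G(D)$. So $\nu$ is a product of three commutators and the element $y_1'y_2'y_3'\in G(D)$. By Proposition 13 applied to $G(D)\cong G$, followed by Lemma 6, that element is a product of two commutators in $G$. Therefore
$$\mathrm{cl}_G(f)\le2+3+2=7.$$
Corollary 3 now gives the bounds $7n$ and $14$.

### Boundedness

Every $u\in\mathcal P$ is a product of $r$ elements of norm at most $2/r$. To see this, suppose $|u|>1/r$ and choose $Y\subset\operatorname{supp}u$ of volume $1/r$. Let $u'$ agree with $u$ on $Y$, map $uY\setminus Y$ onto $Y\setminus uY$ by (F1), and be trivial elsewhere. Then $|u'|\le2/r$ and $|u'^{-1}u|\le|u|-1/r$. Now iterate.

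Apply this to $f\in G$. Approximate the first $r-1$ factors by elements of $G$, and solve for the last factor. This writes $f$ as a product of $r$ elements of $G$ of norm less than $3/r$. Lemma 5 and rescaling then give:

**(5)** If $B$ is an open ball of finite volume, every element of $G(B)$ is a product of $3r$ elements, each lying in $G(B')$ for a ball $B'\subset B$ with $\operatorname{vol}B'<3\operatorname{vol}(B)/r$.

Let $M$ be any of the manifolds in Theorem A, and let $\|\cdot\|$ be a conjugation-invariant norm on $G(M)$. Fix a volume-preserving copy $D\subset M$ of a small open cube, and $t\in G(M)$ with $tD\cap D=\varnothing$. For $a,b\in G(D)$ we have the standard displacement identity $[a,b]=[[a,t],b]$, so $\|[a,b]\|\le4\|t\|$. The norm is therefore at most $28\|t\|$ on $G(D)$.

By (M3) and (M2), the same bound holds on $G(B')$ for every ball $B'\subset M$ of volume less than $\operatorname{vol}D$. Choose $r>3\operatorname{vol}M/\operatorname{vol}D$. By (5), the norm is at most $84r\|t\|$ on $G(B)$ for every open ball $B\subset M$.

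If $M$ is itself an open ball, this proves that the norm is bounded. If $M$ is closed and simply connected, Corollary 3 bounds it by $84nr\|t\|$. Finally, a homogeneous quasimorphism is bounded on commutators, so it vanishes on a uniformly perfect group. ∎
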